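# Linearly-constrained loops have an undecidable halting problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** A single-path linear-constraint (SLC) loop repeatedly replaces a vector by any successor allowed by one fixed system of linear inequalities. We show that termination of such a loop from a given initial state is undecidable over the integers, the rationals and the reals. One loop with seven variables and integer coefficients suffices for all three domains. We simulate a Turing machine by a piecewise affine folding system (F) and relax its transitions to their convex hull, which gives a loop (RF). The relaxation error is recorded by an exact penalty that is carried along by linear constraints. A bounded box forces this penalty to vanish, so that (F) and (RF) have the same infinite runs from every consistent state. Undecidability is also obtained for reachability in SLC loops, for membership in the maximal controlled invariant set of a constrained linear system, and for distributional safety of Markov decision processes.

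## 1. Introduction

A single-path linear-constraint (SLC) loop over a domain $\mathbb D\in\{\mathbb Z,\mathbb Q,\mathbb R\}$ is the nondeterministic program

$$
\textbf{while}\ \text{ some } y'\in\mathbb D^d \text{ satisfies } Ay+A'y'\le b\ \ \textbf{do}\ \ y:=\text{any such } y' . \tag{1.1}
$$

Here $A$, $A'$ and $b$ have rational entries. A *run* is a finite or infinite sequence $y_0,y_1,\dots$ in $\mathbb D^d$ with $Ay_t+A'y_{t+1}\le b$ at every step. The loop *terminates from* $y_0$ if no infinite run starts at $y_0$. The *halting problem* asks whether a given loop terminates from a given rational $y_0\in\mathbb D^d$. The *uniform termination problem* asks whether it terminates from every state.

SLC loops are a basic model in program verification, where they are usually analyzed through ranking functions [20] and nontermination certificates [16]. For deterministic affine updates, uniform termination is decidable over $\mathbb R$, $\mathbb Q$ and $\mathbb Z$, by Tiwari [22], Braverman [10], and Hosseini, Ouaknine and Worrell [14], respectively. Decision procedures also exist for octagonal constraints [9] and for uniform termination with two real variables [13]. The halting problem contains the Positivity problem for linear recurrences, whose decidability is a long-standing question [19].

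In [4], Ben-Amram, Genaim and Masud prove that termination over $\mathbb Z$ is undecidable if one irrational coefficient is allowed, or if the update has two affine pieces. For rational SLC loops they simulate Petri nets, obtain EXPSPACE-hardness for partially specified inputs, and leave decidability open. The survey [5] gives a later account of the problem. In control theory, Fijalkow et al. [12] prove that reachability for linear systems is undecidable with nonconvex control sets, and is Skolem- and Positivity-hard with convex polytopes.

These undecidability proofs rely on a case distinction, as do the classical simulations of Turing machines by piecewise affine maps [15, 21]. The transition relation of (1.1) is convex, so it admits every mixture of the cases. For example, consider $x'=\lambda(|x|-1)$ on $\frac12\le|x|\le\frac32$. This system has no step from $x=0$. However, it has steps from $1$ to $0$ and from $-1$ to $0$, so its convex hull can stay at $0$ forever.

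In this paper we rule out such mixtures by adapting an idea of Liu, Liu and Chen [17], who build on the exact penalty analysis of Cui, He and Pang [11]. To train autoencoders, they replace the equation $v=(a)_+$ by the linear constraints $v\ge a$, $v\ge0$. The violation then has a fixed sign, and a penalty whose weight exceeds a Lipschitz modulus over a bounded box restores the equation. A loop has no objective function, so our task is to impose such a penalty by linear constraints alone.

### 1.1. Folding Systems

Fix an integer $N\ge1$ and put $\lambda=2N^2+72$. A *mode* is a pair $j=(q_j,\sigma_j)\in\{1,\dots,N\}\times\{-1,1\}$. Each mode is assigned a successor $\tau_j\in\{1,\dots,N\}$ and a rational number $\beta_j$ with $|\beta_j|\le\frac32$. States are vectors

$$
z=(c,x,g,w,m,n)\in\mathbb R^7,\qquad c=(c_1,c_2).
$$

The domain of mode $j$ is the box

$$
D_j=\left\{z:\ c=(q_j,q_j^2),\ \ \tfrac12\le\sigma_jx\le\tfrac32,\ \ 0\le g\le3,\ \ |w|\le2,\ \ 0\le m,n\le1\right\},
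$$

and its update is the affine map $z'=F_j(z)$ given by

$$
\begin{aligned}
c'&=(\tau_j,\tau_j^2),\qquad m'=\lambda^{-2}m,\qquad n'=\lambda^{-4}n,\\
x'&=\lambda(\sigma_jx-1)+\beta_jm,\\
w'&=\lambda^{-2}\big[\lambda(\sigma_jw-m)+\beta_jn\big],\\
g'&=\lambda^2(g-2\sigma_jx+1)+2\lambda\beta_j(\sigma_jw-m)+\beta_j^2n .
\end{aligned}\tag{1.2}
$$

The boxes are pairwise disjoint, so we obtain a deterministic Folding (F) system

$$
(z,z')\in\Omega_1:=\bigcup_j\{(z,F_j(z)):z\in D_j\}. \tag{F}
$$

The pair $c$ holds a control state. The digits of $x$ hold a queue, and $m$ marks the end of that queue. The variables $g,w,n$ are meant to equal $x^2,mx,m^2$.

### 1.2. Our Focuses and Motivation

The set $\Omega_1$ is not convex. We therefore pass to the Relaxed Folding (RF) loop

$$
(z,z')\in\Omega_2:=\operatorname{co}(\Omega_1)=\{(z,z'):Az+A'z'\le b\}. \tag{RF}
$$

This is a rational polytope, and integer data $A,A',b$ can be computed from (1.2).

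To see why the relaxation can be exact, suppose that all $\beta_j$ vanish. A relaxed step then satisfies

$$
x'=\lambda(u-1),\qquad g'=\lambda^2(g-2u+1)\qquad\text{for some }u\ge|x| .
$$

With $u=2v-x$, the condition $u\ge|x|$ is the relaxation $v\ge(x)_+$ of [17]. Although both updates are linear, they imply

$$
x'^2-g'=\lambda^2(x^2-g)+4\lambda^2\,v(v-x). \tag{1.3}
$$

The last term is nonnegative and vanishes exactly when $v=(x)_+$. Thus $x^2-g$ accumulates all past violations with geometrically growing weights. If it starts at zero and the state stays in a box forever, no violation can occur.

With $\beta_j=0$ the system only consumes digits. Writing digits creates cross terms whose relaxation errors have no fixed sign. The main work is to show that the penalty dominates these errors.

For integer runs we rescale. Given $Y=(\bar Y,M)\in\mathbb R^6\times\mathbb R$ with $M>0$, put $z(Y)=(\bar Y,1)/M$. The Integer Relaxed Folding (IRF) loop is

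$$
M\ge1,\qquad M'=\lambda^4M,\qquad \lambda^4A\binom{\bar Y}{1}+A'\binom{\bar Y'}{1}\le M'b . \tag{IRF}
$$

It is an SLC loop with seven variables and integer coefficients.

### 1.3. Contribution

We prove that (F), (RF) and (IRF) have the same infinite runs from consistent states, up to rescaling (Theorems 2.4 and 2.5). We then simulate a universal Turing machine and conclude that the halting problem for SLC loops is undecidable over $\mathbb Z$, $\mathbb Q$ and $\mathbb R$ (Theorem 3.4). The loop is fixed, and the input is a single initial point. Over $\mathbb Q$ and $\mathbb R$ the transition relation can also be taken to be bounded. To the best of our knowledge, this is the first undecidability result for termination of SLC loops with rational coefficients. It settles the question left open in [4] in its version with a specified input. It does not settle uniform termination.

The same construction gives undecidability of reachability, of membership in a maximal controlled invariant set, and of distributional safety for Markov decision processes (Theorems 4.1–4.3).

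Besides [17], several ingredients come from earlier work. Ben-Tal and Nemirovski [6] use the fact that a relaxed fold can only increase the Euclidean norm. Convex hulls of unions of polyhedra are the subject of Balas [3]. Storing a word in the digits of a number follows [15, 21], and Monniaux [18] uses a parabola to exclude convex combinations of configurations. Our addition is to propagate the penalty by a linear recurrence and to keep it exact while new digits are written.

### 1.4. Notations and Organizations

We write $(a)_+=\max\{a,0\}$, and $\operatorname{co}(\Omega)$ denotes the convex hull of $\Omega$. A prime marks the next state, and "r.e." stands for recursively enumerable.

Section 2 compares the runs of (F), (RF) and (IRF). Section 3 gives the reduction and the main theorem. Section 4 contains the applications, and Section 5 discusses what remains open. The universal machine is constructed in Appendix A.

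## 2. Model Analysis

The results of this section hold for every choice of $N$, $\tau_j$ and $\beta_j$ as in Section 1.1.

### 2.1. Preliminaries

**Definition 2.1.** A state $z$ is *consistent* if $c=(q,q^2)$ for some $q\in\{1,\dots,N\}$, and $g=x^2$, $w=mx$, $n=m^2$. For an arbitrary state we put

$$
\iota(z)=\min_{q\in\{1,\dots,N\}}\,(c_2-2qc_1+q^2),\qquad r(z)=w-mx,
$$

and define the *penalty* and the *residual* by

$$
\mathcal P(z)=x^2-g,\qquad \mathcal R(z)=\iota(z)+|r(z)| .
$$

Both $\mathcal P$ and $\mathcal R$ vanish at consistent states. They appear only in the analysis and are not variables of the loop.

**Lemma 2.2.** *If $z$ is consistent, then so is $F_j(z)$ for every mode $j$.*

*Proof.* Since $\sigma_j^2=1$, we have

$$
x'^2=\lambda^2(x^2-2\sigma_jx+1)+2\lambda\beta_j(\sigma_jmx-m)+\beta_j^2m^2=g' .
$$

Similarly, $m'x'=\lambda^{-2}[\lambda(\sigma_jmx-m)+\beta_jm^2]=w'$ and $m'^2=n'$. ∎

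Each set in the union $\Omega_1$ is convex. Hence every $(z,z')\in\Omega_2$ can be written as

$$
z=\sum_j\theta_jz^j,\qquad z'=\sum_j\theta_jF_j(z^j),\qquad z^j\in D_j,\quad\theta_j\ge0,\quad\sum_j\theta_j=1 . \tag{2.1}
$$

We denote the coordinates of $z^j$ by $x_j,g_j,w_j,m_j,n_j$. From (2.1),

$$
\iota(z)=\min_q\sum_j\theta_j(q_j-q)^2\ge0,\qquad \iota(z')=\min_q\sum_j\theta_j(\tau_j-q)^2\ge0 . \tag{2.2}
$$

Moreover, $|x|\le\frac32$ and $g\ge0$. Therefore

$$
\mathcal P(z)\le\tfrac94\qquad\text{whenever } z \text{ has a successor in (RF).} \tag{2.3}
$$

### 2.2. Finite and Infinite Runs

The next lemma extends (1.3) to a general step.

**Lemma 2.3.** *Let $(z,z')\in\Omega_2$ with $n=m^2$ and $\mathcal R(z)\le\mathcal P(z)$. Then:*

*(a) $n'=m'^2$ and $\mathcal R(z')\le\mathcal P(z')$.*

*(b) $\mathcal P(z')\ge2\mathcal P(z)\ge0$.*

*(c) If $\mathcal P(z')=0$, then $(z,z')\in\Omega_1$.*

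*Proof.* Fix a representation (2.1). We abbreviate $\iota(z),r(z),\mathcal P(z),\mathcal R(z)$ by $\iota,r,\mathcal P,\mathcal R$. By (2.2), $\mathcal P\ge\mathcal R\ge0$. The updates of $m$ and $n$ are the same in all modes, so $m'=\lambda^{-2}m$ and $n'=\lambda^{-4}n=m'^2$.

Firstly, we measure the violation of the fold. Put

$$
p=\sum_{\sigma_j=1}\theta_j,\qquad \rho=\min\{p,1-p\},\qquad
x^+=\sum_{\sigma_j=1}\theta_jx_j,\qquad x^-=-\sum_{\sigma_j=-1}\theta_jx_j .
$$

Then $x=x^+-x^-$, and $u:=x^++x^-=\sum_j\theta_j\sigma_jx_j$ lies in $[\frac12,\frac32]$. The boxes give $\frac p2\le x^+\le\frac{3p}2$ and $\frac{1-p}2\le x^-\le\frac{3(1-p)}2$. Let $\sigma=1$ if $p\ge\frac12$, and $\sigma=-1$ otherwise. It follows that

$$
u^2-x^2=4x^+x^-\ge p(1-p)\ge\frac\rho2,\qquad 0\le u-\sigma x\le3\rho . \tag{2.4}
$$

Secondly, we compare the step with a single mode. Let $q$ attain the minimum defining $\iota(z)$, and put

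$$
k=(q,\sigma),\qquad \beta=\beta_k,\qquad \kappa=1-\theta_k .
$$

By (2.2), the modes with $q_j\ne q$ have total weight at most $\iota$. The modes with $\sigma_j\ne\sigma$ have total weight $\rho$. Hence

$$
\kappa\le\iota+\rho . \tag{2.5}
$$

Averaging (1.2) gives

$$
\begin{aligned}
x'&=\hat x+\xi,\qquad\text{where }\hat x=\lambda(u-1)+\beta m,\\
w'&=\lambda^{-2}\big[\lambda(\sigma w-m)+\beta n+\eta\big],\\
g'&=\lambda^2(g-2u+1)+2\lambda\beta(\sigma w-m)+\beta^2n+\zeta,
\end{aligned}
$$

with the error terms

$$
\begin{aligned}
\xi&=\sum_{j\ne k}\theta_j(\beta_j-\beta)m_j,\\
\eta&=\sum_{j\ne k}\theta_j\big[\lambda(\sigma_j-\sigma)w_j+(\beta_j-\beta)n_j\big],\\
\zeta&=\sum_{j\ne k}\theta_j\big[2\lambda\beta_j(\sigma_jw_j-m_j)-2\lambda\beta(\sigma w_j-m_j)+(\beta_j^2-\beta^2)n_j\big].
\end{aligned}
$$

From $|\beta_j|\le\frac32$, $|w_j|\le2$ and $0\le m_j,n_j\le1$, we obtain

$$
|\xi|\le3\kappa,\qquad|\eta|\le(4\lambda+3)\kappa\le5\lambda\kappa,\qquad|\zeta|\le(18\lambda+3)\kappa\le19\lambda\kappa . \tag{2.6}
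$$

We also need the quantity $s=\sigma w-mu=\sigma r-m(u-\sigma x)$. By (2.4) and $0\le m\le1$,

$$
|s|\le|r|+3\rho . \tag{2.7}
$$

Thirdly, we bound the new residual from above. Since $n=m^2$,

$$
r(z')=w'-m'x'=\lambda^{-2}(\lambda s+\eta-m\xi).
$$

Together with (2.6), (2.7) and $\lambda\ge6$, this yields $|r(z')|\le|r|+\rho+\kappa$. Choosing $q=\tau_k$ in the second formula of (2.2) gives $\iota(z')\le N^2\kappa$. By (2.5),

$$
\mathcal R(z')\le(N^2+1)(\iota+\rho)+|r|+\rho\le(N^2+2)(\mathcal R+\rho). \tag{2.8}
$$

Next, we bound the new penalty from below. Expanding $\hat x^2$ and using $n=m^2$ once more,

$$
\hat x^2-g'=\lambda^2(u^2-g)-2\lambda\beta s-\zeta
=\lambda^2\big(\mathcal P+u^2-x^2\big)-2\lambda\beta s-\zeta .
$$

Since $|\hat x|\le\frac\lambda2+\frac32\le\lambda$, we have $x'^2\ge\hat x^2-2|\hat x||\xi|\ge\hat x^2-6\lambda\kappa$. Therefore

$$
\begin{aligned}
\mathcal P(z')&\ge\lambda^2\left(\mathcal P+\tfrac\rho2\right)-3\lambda(|r|+3\rho)-25\lambda\kappa\\
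&\ge\lambda^2\left(\mathcal P+\tfrac\rho2\right)-34\lambda(\mathcal R+\rho),
\end{aligned}\tag{2.9}
$$

where the first inequality uses (2.4), (2.6) and (2.7), and the second uses (2.5).

Finally, put $E=\mathcal P+\rho/2\ge0$. The hypothesis $\mathcal R\le\mathcal P$ gives $\mathcal R+\rho\le2E$. As $\lambda-68=2N^2+4$, inequalities (2.9) and (2.8) imply

$$
\mathcal P(z')\ge\lambda(\lambda-68)E\ge(2N^2+4)E\ge\mathcal R(z') .
$$

This proves (a) and (b). If $\mathcal P(z')=0$, then $E=0$, so $\mathcal P=\mathcal R=\rho=0$. By (2.5), $\kappa=0$. Hence $z=z^k\in D_k$ and $z'=F_k(z)$, which proves (c). ∎

We can now show that the penalty is exact.

**Theorem 2.4.** *Let $z_0$ be consistent.*

*(a) If $z_0,\dots,z_t$ is a real run of (RF) with $\mathcal P(z_t)=0$, then it is a run of (F).*

*(b) An infinite sequence starting at $z_0$ is a real run of (RF) if and only if it is a run of (F). In particular, (RF) has at most one infinite run from $z_0$.*

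*Proof.* The state $z_0$ satisfies $n=m^2$ and $\mathcal R=\mathcal P=0$. By Lemma 2.3(a) and induction, Lemma 2.3 applies to every step of a run from $z_0$.

(a) By Lemma 2.3(b), the penalties are nonnegative and nondecreasing, so they all vanish. Lemma 2.3(c) shows that every step belongs to $\Omega_1$.

(b) Runs of (F) are runs of (RF) because $\Omega_1\subset\Omega_2$. Conversely, along an infinite run of (RF), Lemma 2.3(b) and (2.3) give

$$
0\le2^i\,\mathcal P(z_t)\le\mathcal P(z_{t+i})\le\tfrac94\qquad\text{for all }t,i\ge0 .
$$

Hence $\mathcal P(z_t)=0$ for all $t$, and (a) applies. Uniqueness holds because (F) is deterministic. ∎

The assumption on $z_0$ cannot be dropped.

**Example 2.1.** Take $N=1$, $\tau_j=1$ and $\beta_j=0$. Let $\bar z$ have $c=(1,1)$, $x=w=m=n=0$ and $g=\lambda^2/(\lambda^2-1)$. It is the midpoint of the two states obtained by changing $x$ to $1$ and to $-1$, and (F) maps both of them to $\bar z$. Thus (RF) can stay at $\bar z$ forever, whereas (F) has no step from $\bar z$. Here $\mathcal P(\bar z)<0$, and the negative penalty pays for the violations.

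### 2.3. Rescaled Runs

For a state $z$ with $0<n\le1$, put $Y(z)=(c_1,c_2,x,g,w,m,1)/n$. This map is the inverse of $Y\mapsto z(Y)$.

**Theorem 2.5.** *Let $z_0$ have $0<n\le1$. The map $z\mapsto Y(z)$ is a bijection from the real runs of (RF) starting at $z_0$ to the real runs of (IRF) starting at $Y(z_0)$.*

*Proof.* Dividing the last constraint of (IRF) by $M'=\lambda^4M$ turns it into $(z(Y),z(Y'))\in\Omega_2$. So every run of (IRF) gives a run of (RF). Conversely, every step of (RF) has $n'=\lambda^{-4}n$. Along a run from $z_0$, the number $M=1/n$ therefore satisfies $M\ge1$ and $M'=\lambda^4M$, and the last constraint of (IRF) follows by multiplying by $M'$. ∎

For a consistent $z_0$ with $0<n\le1$, the relations between the three models are as follows.

$$
\boxed{
\begin{array}{lcc}
\text{(F):}&\text{infinite run from }z_0&\text{finite run from }z_0\\
&\Downarrow\ \Uparrow&\Downarrow\ \Uparrow\ {\scriptstyle\text{if }\mathcal P=0\text{ at the end}}\\
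\text{(RF):}&\text{infinite run from }z_0&\text{finite run from }z_0\\
&\Downarrow\ \Uparrow&\Downarrow\ \Uparrow\\
\text{(IRF):}&\text{infinite run from }Y(z_0)&\text{finite run from }Y(z_0)
\end{array}}
$$

## 3. A Reduction from the Halting Problem

We now choose $N$, $\tau_j$ and $\beta_j$ so that (F) simulates a universal Turing machine. The simulation passes through a queue machine whose queue grows at a fixed rate, which is what allows $m$ and $n$ to have the same update in all modes.

### 3.1. Reduction Framework

**Definition 3.1.** A *folding machine* has states $1,\dots,N$, one of which is a halting state $h$. For each mode $j=(q,\sigma)$ it has a successor state $\tau_j$ and an output word $b_j$. If $q\ne h$, then $b_j\in\{-1,1\}^3$. If $q=h$, then $\tau_j=h$ and $b_j$ is empty.

A configuration is a state together with a word over $\{-1,1\}$. If the word is nonempty, the machine makes the step

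$$
(q;\ a_0,a_1,\dots,a_{\ell-1})\ \longmapsto\ (\tau_j;\ a_0a_1,\dots,a_0a_{\ell-1},\ b_j),\qquad j=(q,a_0). \tag{3.1}
$$

If the word is empty, there is no step.

Thus a step removes the first sign, multiplies the remaining signs by it, and appends $b_j$. Fix a Turing machine $U$ whose halting problem is r.e.-complete.

**Lemma 3.2.** *There are a folding machine and a computable map from inputs $\omega$ of $U$ to configurations $K(\omega)$, each with a nonempty word and a state other than $h$, such that:*

*(a) If $U$ does not halt on $\omega$, the run from $K(\omega)$ is infinite and never enters $h$.*

*(b) If $U$ halts on $\omega$, the run from $K(\omega)$ reaches the configuration $(h;1)$ and stops one step later.*

This is a variant of the standard simulation of Turing machines by queue machines, and it is proved in Appendix A.

From now on we use this machine. We keep its $N$ and $\tau_j$, and put

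$$
\beta_j=\begin{cases}b_{j,1}+b_{j,2}\lambda^{-1}+b_{j,3}\lambda^{-2},&q_j\ne h,\\ 0,&q_j=h.\end{cases}
$$

Then $|\beta_j|\le\frac32$, and (F), (RF) and (IRF) are fixed once and for all. For a configuration $K=(q;a_0,\dots,a_{\ell-1})$ and $m\in(0,1]$, define the consistent state

$$
z(K,m)=(q,\,q^2,\,x,\,x^2,\,mx,\,m,\,m^2),\qquad x=\sum_{i=0}^{\ell-1}a_i\lambda^{-i}. \tag{3.2}
$$

**Algorithm 3.1** (The reduction).

1. Given $\omega$, compute $K(\omega)$, and let $\ell_0$ be the length of its word.
2. Set $z_0(\omega):=z(K(\omega),\lambda^{1-\ell_0})$.
3. Set $Y_0(\omega):=Y(z_0(\omega))$.

### 3.2. Correctness Analysis

**Lemma 3.3.** *Let $K_0,K_1,\dots$ be the maximal run of the folding machine from $K(\omega)$, and put $m_t=\lambda^{1-\ell_0-2t}$. Then $z_t=z(K_t,m_t)$ is the maximal run of (F) from $z_0(\omega)$, and $Y(z_t)\in\mathbb Z^7$ for every $t$.*

*Proof.* Write $K_t=(q;a_0,\dots,a_{\ell-1})$ and let $x$ be as in (3.2). Each step from a state other than $h$ lengthens the word by two, and $h$ is never left. Hence $\ell\le\ell_0+2t$, with equality if $q\ne h$.

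If $\ell=0$, then $x=0$ and $z_t$ lies in no box. So both runs stop.

If $\ell\ge1$, let $j=(q,a_0)$. We have $|a_0x-1|\le1/(\lambda-1)\le\frac12$. Together with $0<m_t\le1$, this gives $z_t\in D_j$. Moreover,

$$
\lambda(a_0x-1)=\sum_{i=1}^{\ell-1}a_0a_i\,\lambda^{-(i-1)},
$$

which encodes the first $\ell-1$ signs on the right of (3.1). If $q\ne h$, then $m_t=\lambda^{-(\ell-1)}$, so adding $\beta_jm_t$ places $b_j$ in positions $\ell-1,\ell,\ell+1$. If $q=h$, nothing is added. Thus the coordinates $c,x,m$ of $F_j(z_t)$ agree with those of $z_{t+1}$. Both states are consistent, by Lemma 2.2 and (3.2), so they are equal.

Finally, $1/m_t$ is an integer, and so is $x/m_t$ because $\ell\le\ell_0+2t$. Therefore

$$
Y(z_t)=m_t^{-2}\,(q,\,q^2,\,x,\,x^2,\,m_tx,\,m_t,\,1)\in\mathbb Z^7. \qquad∎
$$

We arrive at the main result.

**Theorem 3.4.** *For every input $\omega$, the following statements hold.*

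*(a) If $U$ halts on $\omega$, then (RF) has no infinite real run from $z_0(\omega)$, and (IRF) has no infinite real run from $Y_0(\omega)$.*

*(b) If $U$ does not halt on $\omega$, then each loop has exactly one infinite real run from its initial state. This run is rational for (RF) and integral for (IRF).*

*Consequently, there is a fixed SLC loop with seven variables and integer coefficients for which termination from a given integer state is undecidable over each of $\mathbb Z$, $\mathbb Q$ and $\mathbb R$. Over $\mathbb Q$ and $\mathbb R$, with rational initial states, the same holds for a fixed loop with seven variables whose transition relation is a polytope.*

*Proof.* By Lemmas 3.2 and 3.3, the run of (F) from $z_0(\omega)$ is infinite exactly when $U$ does not halt on $\omega$. The state $z_0(\omega)$ is consistent and has $0<n\le1$. Theorems 2.4(b) and 2.5 now give (a), as well as existence and uniqueness in (b). Rationality and integrality follow from Lemma 3.3.

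Hence, over each of the three domains, (IRF) terminates from $Y_0(\omega)\in\mathbb Z^7$ if and only if $U$ halts on $\omega$. The same holds for (RF) and $z_0(\omega)$ over $\mathbb Q$ and $\mathbb R$. ∎

For the loop (IRF), the halting problems over $\mathbb Z$ and $\mathbb R$ are in fact r.e.-complete. Indeed, the runs of a given length from a given state form a finite set over $\mathbb Z$ and a rational polytope over $\mathbb R$. By compactness, the loop terminates exactly when one of these sets is empty, and emptiness is decidable.

Theorem 3.4 also shows that nontermination from a given state is not r.e. Hence no family of finite, effectively checkable certificates can be both sound and complete for it.

## 4. Applications

In this section, $z_0=z_0(\omega)$. The run of (F) from $z_0$ has at least two steps, and we denote its next two states by $z_1$ and $z_2$. They are rational and computable from $\omega$.

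### 4.1. Reachability

**Theorem 4.1.** *(a) For the loop (IRF) and a fixed rational polyhedron, it is undecidable over each of $\mathbb Z$, $\mathbb Q$ and $\mathbb R$ whether some run from a given state reaches the polyhedron.*

*(b) There are a rational polytope in $\mathbb R^8\times\mathbb R^8$ and a target point such that, for the corresponding loop, it is undecidable over $\mathbb Q$ and $\mathbb R$ whether some run from a given state reaches the target.*

*Proof.* Let $T=\{z\in D_{(h,1)}:x=g=1\}$. If $U$ halts on $\omega$, the run of (F) passes through a state $z((h;1),m_t)$, which lies in $T$. Conversely, $\mathcal P$ vanishes on $T$. By Theorem 2.4(a), a run of (RF) from $z_0$ that ends in $T$ is a run of (F). The folding machine then enters $h$, so $U$ halts on $\omega$.

(a) Take the polyhedron $\{Y:M\ge1,\ z(Y)\in T\}$, and apply Theorem 2.5 and Lemma 3.3.

(b) Add one coordinate, and take the convex hull of

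$$
\{((z,0),(z',0)):(z,z')\in\Omega_2\}\ \cup\ \{((z,0),(0,1)):z\in T\}.
$$

Every state with a successor has last coordinate $0$. So in a run ending at $(0,1)$, all steps but the last come from $\Omega_2$, and the last step starts in $T\times\{0\}$. Thus $(0,1)$ is reachable from $(z_0,0)$ exactly when (RF) reaches $T$ from $z_0$. ∎

### 4.2. Controlled Invariant Sets

Consider a linear system $\xi_{t+1}=G\xi_t+Hu_t$ with polytopic constraints $\xi_t\in\mathcal X$ and $u_t\in\mathcal U$. Its *maximal controlled invariant set* consists of the states $\xi_0$ from which the constraints can be met forever. It is classically obtained as the limit of a decreasing sequence of polytopes [7, 8].

**Theorem 4.2.** *There is a fixed system with rational data, 14 states and 7 inputs, for which membership of a rational point in the maximal controlled invariant set is undecidable.*

*Proof.* Write $\xi=(\xi^1,\xi^2)\in\mathbb R^7\times\mathbb R^7$ and let $\xi_{t+1}=(\xi_t^2,u_t)$. Take $\mathcal X=\Omega_2$, and let $\mathcal U$ be a rational box containing every $z'$ with $(z,z')\in\Omega_2$. The admissible infinite trajectories from $(z_0,z_1)$ correspond exactly to the infinite runs of (RF) that begin with $z_0,z_1$. By Theorems 2.4(b) and 3.4, such a run exists if and only if $U$ does not halt on $\omega$. ∎

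### 4.3. Markov Decision Processes

For a finite Markov decision process (MDP), an initial distribution $\mu_0$ and a randomized strategy determine the distribution $\mu_t$ of the state at each time $t$. The *distributional safety problem* asks whether some strategy keeps all $\mu_t$ in a given polytope. It is studied in [1, 2], where the version with a given $\mu_0$ is noted to be Skolem-hard.

**Theorem 4.3.** *There are a fixed MDP and a fixed rational polytope $\mathcal S$ of distributions for which distributional safety from a given rational $\mu_0$ is undecidable. This holds for history-dependent strategies as well as for time-dependent Markov strategies.*

*Proof.* Let $V$ be the vertex set of $\Omega_2$, and write $v=(v^-,v^+)\in\mathbb R^7\times\mathbb R^7$ for $v\in V$. The MDP has states $V\times V$ and actions $V$. Action $v_3$ leads from $(v_1,v_2)$ to $(v_2,v_3)$. Put

$$
\mathcal S=\Big\{\mu:\ \sum_{v_1,v_2}\mu(v_1,v_2)\,(v_1^+-v_2^-)=0\Big\}.
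$$

By linear programming, compute rational distributions $\nu_0,\nu_1$ on $V$ with barycenters $(z_0,z_1)$ and $(z_1,z_2)$. Let $\mu_0=\nu_0\otimes\nu_1$.

Suppose that $U$ does not halt on $\omega$, and let $z_0,z_1,z_2,\dots$ be the infinite run of (F). For $t\ge2$, choose a distribution $\nu_t$ on $V$ with barycenter $(z_t,z_{t+1})$. The strategy that draws its action at time $t$ from $\nu_{t+2}$ gives $\mu_t=\nu_t\otimes\nu_{t+1}\in\mathcal S$ for all $t$.

Conversely, suppose that some strategy keeps every $\mu_t$ in $\mathcal S$. Let $(y_t,y_t')\in\Omega_2$ be the barycenter of the first marginal of $\mu_t$. The second marginal of $\mu_t$ is the first marginal of $\mu_{t+1}$, so $\mu_t\in\mathcal S$ means $y_t'=y_{t+1}$. Since $y_0=z_0$, we obtain an infinite run of (RF) from $z_0$. By Theorem 3.4, $U$ does not halt on $\omega$. ∎

## 5. Conclusion

A convex transition relation admits every mixture of the branches of a program, and this is the obstacle to simulating a machine by an SLC loop. We have shown that a one-sided relaxation with an exact penalty removes all mixtures from the infinite runs that start at a consistent state. As a result, the halting problem for SLC loops is undecidable over $\mathbb Z$, $\mathbb Q$ and $\mathbb R$, already for one loop with seven variables.

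The initial state is essential to the argument. If the transition relation is a polytope, every limit point of the averages $\frac1t\sum_{i<t}(y_i,y_{i+1})$ along an infinite run has the form $(y,y)$ and lies in the polytope. Uniform termination over $\mathbb R$ or $\mathbb Q$ is then decidable by linear programming. Our results do not decide uniform termination for unbounded relations. They also do not apply to deterministic affine loops, or to linear systems with convex input constraints and no state constraints [12]. We do not know the least number of variables for which the halting problem is undecidable.

## Appendix A. Proof of Lemma 3.2

We may assume that $U$ has a one-way infinite tape and never moves off its left end. Write a configuration of $U$ as a nonempty word $C=\gamma_1\cdots\gamma_k$ of cells. A cell holds a tape symbol, and the scanned cell also holds the state of $U$. The next configuration is $\gamma_1'\cdots\gamma_{k+1}'$, where $\gamma_i'$ is a fixed function of $(\gamma_{i-1},\gamma_i,\gamma_{i+1})$. Here $\gamma_0$ is an end marker, and $\gamma_{k+1},\gamma_{k+2}$ are blank. Let $C_0,C_1,\dots$ be the configurations on input $\omega$.

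Firstly, we define a finite transducer. Its letters are the cells, a separator $\#$ and a filler $\circ$. It remembers the last two cells read, and acts as follows.

- On $\gamma_1$ it outputs nothing.
- On $\gamma_{i+1}$, for $i\ge1$, it outputs $\gamma_i'$.
- On $\#$ it outputs $\gamma_k'\gamma_{k+1}'\#$ and clears its memory.
- On $\circ$ it outputs nothing and keeps its memory.

Each output is padded with fillers to exactly three letters. Up to fillers, the transducer turns $C_i\#$ into $C_{i+1}\#$.

Secondly, we construct an ordinary queue machine that removes one sign and appends three signs in each step. Encode the letters by distinct blocks in $\{-1,1\}^p$. The finite control stores the memory of the transducer, the part of the current block read so far, and a buffer of $3p$ signs. During the $p$ steps in which it reads a block, the machine appends the buffer, three signs at a time. It then decodes the block, runs one step of the transducer, and refills the buffer with the encoded output.

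Initially the queue holds the code of $C_0\#$, and the buffer holds the code of $\circ\circ\circ$. The queue only grows, and every appended sign is eventually read. By induction, the letters that are read form the sequence $C_0\#C_1\#C_2\#\cdots$ once the fillers are deleted. After decoding a cell that holds the halting state of $U$, the machine makes one further step, appends $1,1,1$, and enters $h$. Transitions that are never used are defined arbitrarily. Hence the machine enters $h$ exactly when $U$ halts on $\omega$, and otherwise it runs forever.

Finally, we account for the multiplication in (3.1). The folding machine keeps an additional sign $s$ in its control, initially $s=1$. It represents an ordinary queue $e_0,\dots,e_{\ell-1}$ by the word $a_i=se_i$. On reading $a_0$, it recovers $e_0=sa_0$ and performs the ordinary transition. After the step, the remaining signs are $a_0a_i=e_0e_i$. The machine therefore sets $s:=e_0$ and appends the ordinary output multiplied by $e_0$, which preserves the representation. The two copies of $h$ are identified, and in state $h$ the machine behaves as Definition 3.1 prescribes. Let $K(\omega)$ be its initial configuration. Statement (a) follows.

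If $U$ halts on $\omega$, then the last two signs of the word are equal when $h$ is entered. Each later step removes one sign and multiplies all the others by a common sign. So the last two signs stay equal until the configuration is $(h;a,a)$ for some $a\in\{-1,1\}$. The next configuration is $(h;1)$, and the one after it has an empty word. This proves (b). ∎
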